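\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\BB}{{\cal B}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\HH}{{\cal H}}
\newcommand{\Ic}{{\rm C}^{\infty}_{\rm c}}
\newcommand{\Lt}{{\rm L}^2}
\newcommand{\e}{{\rm e}}
\newcommand{\w}{{\rm w}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Gin}{{\rm Gin}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\Proof}{\noindent\underline{Proof}\hskip 0.1in}
\newcommand{\fin}{\hspace{.1in}$\blacksquare$\par\medskip}

\title{NON-SELF-ADJOINT OSCILLATORS,\\ SPECTRAL INSTABILITY AND THE GINIBRE LAW}
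\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the local structure of the spectrum which a small Gaussian
perturbation creates inside the pseudospectrum of a non-self-adjoint
semiclassical operator in dimension $n\geq2$. Around all energies outside a set
of vanishing area, the rescaled eigenvalues converge to the Ginibre point
process, and the operator enters only through the mean density. The perturbation
may be as small as any power of the semiclassical parameter. We also find the
limiting law of the indices of instability of the perturbed eigenvalues. The
results apply to the complex harmonic and anharmonic oscillators.
\end{abstract}

\section{Introduction}

The eigenvalues of the complex harmonic oscillator
\[
   H_c:=-\Delta+c|x|^2 \qquad (\Re c>0,\ \Im c>0)
\]
on $\Lt(\R^n)$ are known explicitly and lie on a single ray. They are also very
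unstable. For $n=1$, Davies \cite{Da} showed that the resolvent norm blows up
along the rays inside the sector $0<\arg z<\arg c$. Boulton \cite{Bo} extended
this to curves whose direction approaches an edge of the sector, and obtained an
enclosure for the pseudospectra. His conjecture about their shape was proved by
Pravda-Starov \cite{PS}. The indices of instability, that is, the norms of the
spectral projections, grow exponentially \cite{DK}. Large resolvents are now
known to occur in any dimension, for semiclassical operators whose symbol $p$
has a non-zero Poisson bracket $\{p,\bar p\}$, see \cite{DSZ}.

The $\varepsilon$-pseudospectrum is the set to which one eigenvalue can be sent
by a perturbation of norm $\varepsilon$. Our interest is in the question which
lies behind this: what does the spectrum look like after a typical small
perturbation? The usual model is
\[
   P+\delta G,
\]
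where $P$ has semiclassical principal symbol $p$, $G$ is a matrix of independent
complex Gaussian variables in the basis of Hermite functions, and $\delta$ is
very small.

On the macroscopic scale the answer is due to Hager \cite{Ha} and to Hager and
Sj\"ostrand \cite{HS}, see also \cite{Sj}. The eigenvalues fill the range of $p$
with the Weyl density $(2\pi h)^{-n}\nu(z)$, where $\nu(z)\,dz$ is the image
under $p$ of the volume of phase space. On the scale of the distance between
eigenvalues, the answer is known for $n=1$, by work of Vogel \cite{Vo} and of
Nonnenmacher and Vogel \cite{NV}. If $p^{-1}(z)$ consists of $2j$ points, the
rescaled eigenvalues converge to the zeros of a $j\times j$ determinant of
Gaussian analytic functions. This limit depends on the operator. For $n\geq2$
the number of approximate eigenstates at a given energy is unbounded, and no gap
separates them from the other states. We know of no earlier result on the local
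statistics in this case.

We show that for $n\geq2$ there is a universal answer. In section 5 (theorem
\ref{main}) we prove that if $h^{k_0}\leq\delta=o(h^{(n+1)/2})$ for some fixed
$k_0$, then
\[
   \frac{{\rm Spec}(P+\delta G)-z}{(2\pi h)^{n/2}}\ \longrightarrow\
   \mbox{the Ginibre process of intensity $\nu(z)$}
\]
in law as $h\to0$. The convergence holds in measure with respect to $z$. A
single realization of $G$ already displays these statistics (corollary
\ref{single}). We also prove (theorem \ref{index}) that the index of instability
$\kappa$ of a typical perturbed eigenvalue near $z$ behaves as
\[
   \kappa^2\sim\frac{h\,\hat b(z)}{2\delta^2\,t}.
\]
Here $\hat b(z)$ is the mean of $|\{p,\bar p\}|$ over $p^{-1}(z)$, and $t$ is a
random variable with density $t\e^{-t}$. For Ginibre matrices this law is due to
Bourgade and Dubach \cite{BD} and to Fyodorov \cite{Fy}.

Since $hH_c$ is unitarily equivalent to $-h^2\Delta+c|x|^2$, these results
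describe $H_c$ at energies of order $1/h$. In the plane no rescaling is needed.
A perturbation whose norm is an arbitrary negative power of the energy turns the
high energy spectrum of $H_c$ into a Ginibre process of intensity
$1/(4\,\Im c)$.

Ginibre statistics are known for matrices with independent entries \cite{MO}.
They have also been obtained for the sum of a given matrix and a Gaussian matrix
of comparable norm, see \cite{ASS}. Here the noise can be far smaller than the
distance between eigenvalues, so that it would have no visible effect on a
normal operator. The statistics are produced by the pseudospectrum.

In section 3 we construct about $h^{1-n}$ approximate eigenstates at each
energy, and we compute the mean number of eigenvalues. Section 4 contains three
lemmas on determinants. They are combined in section 5 in the following way. The
approximate eigenstates give a Schur complement $G_0+X(w)$, where $G_0$ is a
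Gaussian matrix independent of the meromorphic function $X$. We cannot estimate
$X$ directly. However, one part of $X'(0)$ already produces all the eigenvalues
allowed by the Weyl law, and any other non-negligible part of $X$ would produce
more. Hence $X$ is nearly linear, and the limit can be identified.

\section{Definitions and Notation}

We assume throughout that $n\geq2$ and that $h>0$ is small. We use the
semiclassical Weyl calculus as presented in \cite{Zw}. Let $m\geq1$ be an order
function on $\R^{2n}$ which tends to infinity at infinity. Let $S(m)$ be the
class of symbols with all derivatives $O(m)$, and $H(m)$ the corresponding
Sobolev space. We consider
\[
   P:=(p+hp_1)^\w(x,hD),\qquad \Re p\geq m/C-C,
\]
where $p\in S(m)$ is independent of $h$ and $p_1$ is bounded in $S(m)$. The
operators $P$ and $P^*$ have domain $H(m)$ and compact resolvent. Put
\[
   b:=-i\{p,\bar p\},\qquad b_\pm:=\max(\pm b,0).
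\]
The symbol of $[P,P^*]$ is $hb$ modulo $h^2S(m^2)$.

We fix a bounded open set $\Omega\subset p(\R^{2n})$ and suppose that
\begin{equation}\label{bracket}
   b\neq0\quad\mbox{almost everywhere in } p^{-1}(\Omega).
\end{equation}
If $z$ is a regular value of $p$, let $\mu_z$ be the Liouville measure on the
compact manifold $\Sigma_z:=p^{-1}(z)$. Thus $dx\,d\xi=d\mu_z\,dz$, where $dz$
denotes area. We call $z\in\Omega$ {\it regular} if it is a regular value and
$b\neq0$ $\mu_z$-almost everywhere. By Sard's theorem and (\ref{bracket}),
almost every $z\in\Omega$ is regular. For such $z$ put
\[
   \nu(z):=\mu_z(\Sigma_z),\qquad \hat b(z):=\frac1{\nu(z)}\int|b|\,d\mu_z .
\]
Since $b$ vanishes at the critical points of $p$, the image of $dx\,d\xi$ under
$p$ is $\nu(z)\,dz$ in $\Omega$.

These assumptions hold for $-h^2\Delta+V$ whenever $V$ is a polynomial of degree
$k\geq2$ such that $\Re V\geq|x|^k/C-C$ and $\Im V$ is not constant. In this case
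$b=-4\,\xi\cdot\nabla\Im V$. For $V=c|x|^2$ we have
\[
   \nu(t_1+ct_2)=\frac{\pi^n(t_1t_2)^{n/2-1}}{\Gamma(n/2)^2\,\Im c}
   \qquad(t_1,t_2>0).
\]

Fix a ball $\BB:=\{|x|^2+|\xi|^2<L\}$ such that $\Re p>\sup_{z\in\Omega}\Re z$
outside $\BB$. Let $\Pi$ be the spectral projection of $-h^2\Delta+|x|^2$ for
$[0,L]$, let $\HH$ be its range, and let $N:=\dim\HH=O(h^{-n})$. A random
matrix is called {\it standard} if its entries are independent with density
$\pi^{-1}\e^{-|\zeta|^2}$. The norm of a standard $k\times l$ matrix is
$O(\sqrt{k+l})$, both in mean and with probability tending to one. We let $G$ be
a standard matrix on $\HH$, extended by zero to $\Lt(\R^n)$, and we assume that
\begin{equation}\label{delta}
   h^{k_0}\leq\delta=o(h^{(n+1)/2})
\end{equation}
for some fixed $k_0$. In particular $\delta\sqrt N=o(h^{1/2})$.

Put $s:=(2\pi h)^{n/2}$ and
\[
   \Xi_{h,z}:=\{(\lambda-z)/s\,:\,\lambda\in{\rm Spec}(P+\delta G)\},
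\]
counted with algebraic multiplicity. Point configurations carry the vague
topology, and ``dist'' is a bounded metric for the weak convergence of their
laws. The Ginibre process $\Gin(\nu)$ has the correlation functions
\[
   \det\left(\nu\exp\left[\pi\nu\left(w_i\bar w_j-\tfrac12|w_i|^2
   -\tfrac12|w_j|^2\right)\right]\right)_{i,j=1}^k .
\]
It is invariant and ergodic under translations. The eigenvalues of a standard
$M\times M$ matrix converge in law to $\Gin(1/\pi)$ as $M\to\infty$, and their
mean density at the origin is $1/\pi$ for every $M$, see \cite{Gi}.

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator,
Hilbert-Schmidt and trace norms. For matrices $\langle X,Y\rangle:=\tr Y^*X$.
The orthogonal projection onto a subspace $E$ is $\Pi_E$.

Let $Q:=P-z$. If $\chi\in\Ic(\BB)$ equals $1$ near $\Sigma_z$, ellipticity gives
\begin{equation}\label{ell}
   \|(1-\chi^\w)u\|\leq C\|Qu\|+O(h^\infty)\|u\|,
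\end{equation}
and the same estimate holds with $Q^*$. We first reduce the problem to $\HH$.

\begin{proposition}\label{red}
There is a uniformly bounded holomorphic family $A=A(z)$ of operators on $\HH$,
$z\in\Omega$, with the following properties.
\begin{enumerate}
\item The eigenvalues of $P+\delta G$ in $\Omega$ are the zeros of
$\det(A(z)+\delta G)$, with the same multiplicities.
\item For $\chi\in\Ic(\BB)$ we have, modulo $O(h^\infty)$,
\[
   A\Pi\chi^\w=Q\chi^\w,\qquad A^*\Pi\chi^\w=Q^*\chi^\w,\qquad
   A'\Pi\chi^\w=-\chi^\w .
\]
\item There are maps $I,I_*:\HH\to H(m)$ such that $\Pi I=\Pi I_*=1$, $QI=A$,
$Q^*I_*=A^*$ and $I_*^*I=-A'$. For unit vectors $u\in\HH$,
\[
   \|Iu-u\|\leq C\|Au\|+O(h^\infty),\qquad \|I_*u-u\|\leq C\|A^*u\|+O(h^\infty).
\]
\end{enumerate}
\end{proposition}

\Proof By the functional calculus, $P\Pi$ and $P^*\Pi$ are uniformly bounded.
Also $(1-\Pi)\chi^\w=O(h^\infty):\Lt\to H(m)$ for $\chi\in\Ic(\BB)$. We can
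choose such a $\chi$ with $\Re(p-z)+\chi\geq m/C$ for all $z\in\Omega$. By
G\aa rding's inequality, the compressions of $Q$ and $Q^*$ to $\HH^\perp$ then
have real part at least $1/C$. So the first of them has a uniformly bounded
inverse $R_\perp$, which we extend by zero to $\HH$. On $\HH$ put
\[
   A:=\Pi Q-\Pi PR_\perp P,\qquad I:=1-R_\perp P,\qquad I_*:=1-R_\perp^*P^* .
\]
Property 1 is the Schur complement formula. Property 2 holds because
$(1-\Pi)P\Pi\chi^\w$ and $(1-\Pi)P^*\Pi\chi^\w$ are $O(h^\infty)$. The
identities in 3 follow from the definitions and $R_\perp'=R_\perp^2$. The
estimates follow from (\ref{ell}), since $Iu-u=(1-\Pi)Iu$ and likewise for
$I_*$. \fin

\section{Approximate Eigenstates}

In this section we count the small singular values of $Q$, and we show that
almost all of them come from approximate eigenstates of infinite accuracy. The
point $z$ is regular and fixed, and constants may depend on it. The first lemma
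is a count of Landau levels, in the spirit of \cite{De}. Bounds like the one in
its first part appear in \cite{HS}.

\begin{lemma}\label{count}
For $h^{1/2}\leq t\leq1/C$, the operator $Q^*Q$ has at most $Ch^{-n}t^2$
eigenvalues in $[0,t^2]$. Let $\eta=\eta(h)$ tend to zero sufficiently slowly,
and let $\EE$ and $\FF$ be the spectral subspaces of $Q^*Q$ and $QQ^*$ for
$[0,\eta^2h]$. Then
\begin{equation}\label{trace}
   \frac{s^2}h\,\tr(\Pi_\EE\psi^\w)\to\pi\int\psi\,b_+\,d\mu_z,\qquad
   \frac{s^2}h\,\tr(\Pi_\FF\psi^\w)\to\pi\int\psi\,b_-\,d\mu_z
\end{equation}
for all $\psi\in\Ic(\R^{2n})$ and for $\psi=1$.
\end{lemma}

\Proof Let $\phi_\rho$ be the normalized coherent state at $\rho\in\R^{2n}$, so
that
\begin{equation}\label{aw}
   \psi^\w=s^{-2}\int\psi(\rho)\langle\,\cdot\,,\phi_\rho\rangle\phi_\rho\,d\rho+O(h)
\end{equation}
in norm. Put $\omega:=h^{-1/2}(p(\rho)-z)$. A translation and a dilation carry
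$\phi_\rho$ to a fixed Gaussian $\phi$. They carry $h^{-1/2}Q$ to
$\omega+\ell_h$, where $\ell_h$ is the Weyl quantization, with Planck constant
$1$, of
\[
   h^{-1/2}\left(p(\rho+h^{1/2}X)-p(\rho)\right)+h^{1/2}p_1(\rho+h^{1/2}X).
\]
For $\rho$ in a compact set, $\ell_h$ and $\ell_h^*$ are equicontinuous on the
Schwartz space. Hence
$\|(h^{-1}Q^*Q-|\omega|^2)^2\phi_\rho\|\leq C(1+|\omega|)^2$. If $\Pi_t$ is the
spectral projection of $Q^*Q$ for $[0,t^2]$, this gives
\begin{equation}\label{dom}
   \|\Pi_t\phi_\rho\|^2\leq C|\omega|^{-4}\qquad\mbox{for } |p(\rho)-z|\geq2t\geq2h^{1/2}.
\end{equation}
Take $\chi\geq0$ as in (\ref{ell}). For $t\leq1/C$, (\ref{ell}) and (\ref{aw})
imply that the rank of $\Pi_t$ is at most
$2s^{-2}\int\chi\|\Pi_t\phi_\rho\|^2d\rho$. The set $\{|p-z|\leq t\}$ has volume
$O(t^2)$, so the first assertion follows from (\ref{dom}).

Now let $f$ be continuous with compact support. Near $\Sigma_z$ we use
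coordinates $(\omega,\rho_0)\in\C\times\Sigma_z$, in which
$d\rho=h(1+O(|p-z|))\,d\omega\,d\mu_z$. For fixed $(\omega,\rho_0)$, $\ell_h$
converges on the Schwartz space to the quantization $\ell$ of the linear form
$dp(\rho_0)$, and $[\ell,\ell^*]=b(\rho_0)$. The Schwartz space is a core for
$(\omega+\ell)^*(\omega+\ell)$. We therefore have strong resolvent convergence,
and
\[
   \langle f(Q^*Q/h)\phi_\rho,\phi_\rho\rangle\to
   \langle f((\omega+\ell)^*(\omega+\ell))\phi,\phi\rangle .
\]
Up to a metaplectic transformation, $|b|^{-1/2}\ell$ is an annihilation operator
in one variable if $b>0$, and a creation operator if $b<0$. Adding $\omega$
amounts to a translation in the phase plane of that variable. By the
orthogonality relations for these translations, the integral of the right hand
side with respect to $\omega$ is $\pi|b|\sum_{j\geq0}f(j|b|+b_-)$. Dominated
convergence, justified by (\ref{dom}), now gives
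\[
   \frac{s^2}h\,\tr\left(f(Q^*Q/h)\psi^\w\right)\to
   \pi\int\psi\,|b|\sum_{j\geq0}f(j|b|+b_-)\,d\mu_z .
\]
The error in (\ref{aw}) is negligible here because the rank is $O(h^{1-n})$. By
(\ref{ell}) the formula also holds for $\psi=1$.

Suppose that $0\leq f\leq1$, $f(0)=1$ and $f=0$ on $[\varepsilon,\infty)$. Then
$|b|\sum f(j|b|+b_-)$ lies between $b_+$ and $b_++\varepsilon$. Enclosing a
characteristic function between two such $f$ and letting $\varepsilon\to0$
slowly, we obtain the first limit in (\ref{trace}) for $\psi=1$. It follows that
$\|f(Q^*Q/h)-\Pi_\EE\|_1\leq(C\varepsilon+o(1))h^{1-n}$ if also $f=1$ near $0$,
and this gives the limit for every $\psi$. For the second limit replace $Q$ by
$Q^*$. \fin

From now on we fix $\eta$ so that in addition
$\delta\sqrt N=o(\eta h^{1/2})$. Since $Q$ has index zero, $\dim\EE=\dim\FF$.
Therefore
\begin{equation}\label{dim}
   \frac{s^2}h\dim\EE\to\frac\pi2\,\nu(z)\hat b(z)>0 .
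\end{equation}
In particular $\dim\EE$ is of order $h^{1-n}$, and it tends to infinity.

\begin{proposition}\label{quasi}
Fix $k>0$. There exist a subspace $E\subset\HH$ of dimension
$M=(1+o(1))\dim\EE$ and a linear map $R:E\to\HH\ominus E$ such that
$\|R\|\leq\eta^{-1}h^{-1/2}$ and
\[
   \|Ae\|+\|ARe-e\|+\|A'e+e\|\leq h^k\|e\|\qquad(e\in E).
\]
\end{proposition}

\Proof Fix $\psi\in\Ic(\BB\cap\{b>0\})$ with $0\leq\psi\leq1$. Choose
$\theta\in\Ic(\R^{2n})$, non-negative and zero near ${\rm supp}\,\psi$, such
that $b+\theta>0$ on $\Sigma_z$. Then $b+\theta+C|p-z|^2\geq m^2/C$ for large
$C$. By G\aa rding's inequality,
\[
   D:=QQ^*+h\theta^\w\geq\tfrac12Q^*Q+h/C .
\]
Thus $QD^{-1/2}$ and $Q^*D^{-1/2}$ are uniformly bounded, and
$\|D^{-1/2}\|\leq Ch^{-1/2}$. By ellipticity at infinity,
$D^{-1}=O(1/h):\Lt\to H(m^2)$. For $\chi\in\Ic(\R^{2n})$ we have
$[\chi^\w,D]=O(h)Q^*+O(h)Q+O(h^2)$, so that
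$\|[\chi^\w,D]D^{-1}\|\leq Ch^{1/2}$.

Let $\chi_0,\ldots,\chi_{j+1}$ be cut-off functions, each equal to $1$ near the
support of the preceding one. Inserting $\chi_j^\w\cdots\chi_1^\w$ in front of
$\chi_0^\w$ and commuting, we obtain
\[
   (1-\chi_{j+1}^\w)D^{-1}\chi_0^\w=(1-\chi_{j+1}^\w)D^{-1}
   [\chi_j^\w,D]D^{-1}\cdots[\chi_1^\w,D]D^{-1}\chi_0^\w+O(h^\infty).
\]
This is $O(h^{j/2-1}):\Lt\to H(m^2)$. Any number of intermediate cut-off
functions can be used, so $D^{-1}$ preserves microlocalization in a compact set.

Put $W:=Q^*D^{-1}$. Then $\|W\|\leq Ch^{-1/2}$ and $QW=1-h\theta^\w D^{-1}$.
Hence $W$ is a right inverse of $Q$, modulo $O(h^\infty)$, on functions
microlocalized in ${\rm supp}\,\psi$. Let $S:=(1-WQ)\psi^\w$. The ranges of $S$
and $WS$ are microlocalized in ${\rm supp}\,\psi$, and
\[
   QS=O(h^\infty),\qquad QWS=S+O(h^\infty).
\]
Since $\|Q\psi^\w\Pi_\EE\|\leq C(\eta h^{1/2}+h)$, we have
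$\|(S-\psi^\w)\Pi_\EE\|\to0$. By (\ref{trace}),
\[
   \frac{\|(S-1)\Pi_\EE\|_2^2}{\dim\EE}\to
   \gamma:=\frac{\int(1-\psi)^2b_+\,d\mu_z}{\int b_+\,d\mu_z}.
\]
So $\|S-1\|\leq1/2$ on a subspace $\EE'\subset\EE$ of codimension at most
$(4\gamma+o(1))\dim\EE$. Define
\[
   E:=\Pi S\EE',\qquad R(\Pi Su):=(1-\Pi_E)\Pi WSu\quad(u\in\EE').
\]
Then $\|R\|\leq C_\psi h^{-1/2}$, and the three errors are $O(h^\infty)$ by
proposition \ref{red}. The choice of $\psi$ makes $\gamma$ as small as we
please. Letting $\gamma\to0$ slowly with $h$ completes the proof. \fin

We record two consequences of proposition \ref{red}. By its third part, a unit
vector $u\in\HH$ with $\|Au\|=o(\eta h^{1/2})$ lies within $o(1)$ of $\EE$. The
same is true of $A^*$ and $\FF$. Let $F\subset\HH$ have dimension $M$, and
suppose that $\|A\Pi_E\|+\|A^*\Pi_F\|=o(\eta h^{1/2})$. Then $\Pi_E-\Pi_\EE$ and
$\Pi_F-\Pi_\FF$ have rank $O(M)$ and Hilbert-Schmidt norm $o(M^{1/2})$, so that
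\begin{equation}\label{close}
   \|\Pi_E-\Pi_\EE\|_1+\|\Pi_F-\Pi_\FF\|_1=o(M).
\end{equation}
Next let $a\in\Ic(\BB)$ be real. For unit vectors $e\in E$ and $f\in F$, the
second part of the proposition gives $Qa^\w e=a^\w Ae+O(h)=o(h^{1/2})$, and
similarly $Q^*a^\w f=o(h^{1/2})$. From the symbol of $[Q,Q^*]$ we obtain,
uniformly in $e$ and $f$,
\begin{equation}\label{comm}
\begin{split}
   \|A^*\Pi a^\w e\|^2&=h\langle(a^2b)^\w e,e\rangle+o(h),\\
   \|A\Pi a^\w f\|^2&=-h\langle(a^2b)^\w f,f\rangle+o(h).
\end{split}
\end{equation}

We also need the Weyl law in mean. It is a version of the theorem in \cite{HS},
and we include a proof which covers the range (\ref{delta}). Put
$u_h(z):=\Ex\log|\det(A(z)+\delta G)|$. By Jensen's formula,
\begin{equation}\label{J}
   J_h(z,r):=\Ex\sum_{w\in\Xi_{h,z}}\log^+\frac r{|w|}
   =\frac1{2\pi}\int_0^{2\pi}u_h(z+sr\e^{it})\,dt-u_h(z).
\end{equation}

\begin{proposition}\label{weyl}
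Let $\varphi$ be continuous with compact support in $\Omega$, and let $r>0$.
Then
\[
   s^2\,\Ex\sum_{\lambda\in{\rm Spec}(P+\delta G)}\varphi(\lambda)\to\int\varphi\nu\,dz,
   \qquad \int\varphi\,J_h(z,r)\,dz\to\frac{\pi r^2}2\int\varphi\nu\,dz .
\]
\end{proposition}

\Proof Let $z$ be regular and let $\sigma_j$ be the singular values of $A$. By
unitary invariance we may take $A$ diagonal when computing $u_h$. Averaging over
the off-diagonal entries of $G$ can only increase the plurisubharmonic function
$\log|\det|$. Also $|\det(A+\delta G)|\leq\prod(\sigma_j+\delta\|G\|)$. Hence
\[
   \sum_j\max(\log\sigma_j,\ \log\delta-1)\leq u_h(z)\leq\sum_j\log(\sigma_j+h^{1/2}).
\]
Since $QI=A$ and $\|Iu\|\geq\|u\|$, lemma \ref{count} shows that at most
$Ch^{-n}t^2$ of the $\sigma_j$ are below $t$, for $t\geq h^{1/2}$. For small
fixed $t$, the terms with $\sigma_j\leq t$ therefore contribute
$O(h^{1-n}|\log h|+h^{-n}t^2|\log t|)$ to either sum.

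For $\chi\in\Ic(\BB)$, proposition \ref{red} gives
$s^2\tr((A^*A)^j\Pi\chi^\w\Pi)\to\int\chi|p-z|^{2j}$. Moreover
$s^2\|\Pi(1-\chi^\w)\|_2^2\to\int_\BB|1-\chi|^2$, which can be made small. So the
distribution of the $\sigma_j$ converges to that of $|p-z|$ on $\BB$, and
\[
   s^2u_h(z)\to\int_\BB\log|p-z|\,dx\,d\xi .
\]
The functions $s^2u_h$ are subharmonic and uniformly bounded above, and they
converge almost everywhere. Hence they converge in ${\rm L}^1_{\rm loc}(\Omega)$,
by \cite[theorem 4.1.9]{Ho}. Taking Laplacians gives the first assertion. The
second follows from it, because $\int\log^+(r/|w|)\,dw=\pi r^2/2$. \fin

\section{Gaussian Determinants}

This section does not involve the operator $P$. Throughout it $G_0$ is a
standard $M\times M$ matrix. The first lemma gives a lower bound for the mean
number of zeros of $\det(G_0+X(w))$. The second describes $X$ when this bound is
nearly minimal, and the third identifies the zeros in that case.

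\begin{lemma}\label{ineq}
For every $M\times M$ matrix $Z$,
\[
   \Ex\log|\det(G_0+M^{1/2}Z)|\geq\Ex\log|\det G_0|+\tfrac12\log\det(1+Z^*Z).
\]
\end{lemma}

\Proof We may assume that $M^{1/2}Z={\rm diag}(x_1,\ldots,x_M)$ with
$x_i\geq0$. We add the $x_i$ one at a time. Suppose that $x_1,\ldots,x_{k-1}$
have been added. Let $u$ be a unit normal to the columns other than the $k$-th,
and put $t_i:=|u_i|^2$. Adding $x_k$ increases the mean of $\log|\det|$ by
$\Ex\,g(x_k^2t_k)$, where, for a standard variable $\zeta$,
\[
   g(t):=\Ex\log|\zeta+t^{1/2}|-\Ex\log|\zeta|=\frac12\int_0^t\frac{1-\e^{-v}}v\,dv .
\]
This function is increasing and concave.

Let $X$ be the mean of the matrix formed by the $M-1$ columns which define $u$.
The Lebesgue measure on $M\times(M-1)$ matrices decomposes into the uniform
measure in $u$ and the Lebesgue measure on matrices with range in $u^\perp$, the
Jacobian being a constant times $|\det|^2$. So the density of $u$ is
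proportional to
\[
   \e^{-|X^*u|^2}\,\Ex|\det(G'+\Pi_{u^\perp}X)|^2,
\]
where $G'$ is standard of size $M-1$. Expanding in minors and using the
Cauchy-Binet formula, this equals
\[
   \exp\Big(-\sum_{i<k}x_i^2t_i\Big)\sum_{I\subset\{1,\ldots,k-1\}}(M-1-|I|)!\,
   \Big(1-\sum_{i\in I}t_i\Big)\prod_{i\in I}x_i^2 .
\]
It is a non-increasing function of $t_1,\ldots,t_{k-1}$. Under the uniform
measure, $t_k$ is independent of the ratios $t_i/(1-t_k)$, $i\neq k$. When these
ratios are fixed, the density is non-decreasing in $t_k$. Hence
$\Ex\,g(x_k^2t_k)$ is at least its value for uniform $u$.

Write a uniform $u$ as $v/|v|$, with $v$ a standard vector. Then $|v|^2$ has
mean $M$ and is independent of $u$. By concavity the increase is at least
$\Ex\,g(x_k^2|v_k|^2/M)$. This equals $\frac12\log(1+x_k^2/M)$, because
$\zeta+M^{-1/2}x_kv_k$ is Gaussian with variance $1+x_k^2/M$. \fin

Let $d$ be a holomorphic function and $Z$ a meromorphic $M\times M$ matrix, both
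defined near the disc $|w|\leq r$. We call $(d,Z)$ {\it admissible} if
$d(0)\neq0$, $Z(0)=0$, and $d\det(H+Z)$ is holomorphic for every constant matrix
$H$. The {\it characteristic} of the pair is
\[
   T:=\frac1{2\pi}\int_0^{2\pi}\left(\log|d|+\tfrac12\log\det(1+Z^*Z)\right)
   (r\e^{it})\,dt-\log|d(0)| .
\]

\begin{lemma}\label{rigid}
An admissible pair satisfies $T\geq0$ and
$\|Z'(0)\|_2\leq r^{-1}(2T)^{1/2}\e^T$. Consider a sequence of admissible pairs,
of any sizes, with $r$ fixed and $T$ bounded. Let $\tau>0$, and suppose that
there are matrices $\Theta$ such that
\begin{equation}\label{theta}
   \|\Theta\|\to0,\qquad 2\,\Re\langle Z'(0),\Theta\rangle-\|\Theta\|_2^2\geq\tau-o(1).
\end{equation}
Then $2T\geq\tau r^2-o(1)$. If $2T\to\tau r^2$, then $\|\Theta\|_2^2\to\tau$, and
on every smaller disc $d$ eventually has no zeros and
$\|Z(w)-w\Theta\|_2\to0$ uniformly.
\end{lemma}

\Proof The graph of $Z(w)$ extends across the poles to a holomorphic family of
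$M$-dimensional subspaces of $\C^{2M}$. A holomorphic frame for this family gives
$Z=\beta\alpha^{-1}$, where $\alpha$ and $\beta$ are holomorphic and
$\ker\alpha\cap\ker\beta=0$ everywhere. A real analytic positive definite matrix
function on the circle can be written as $\Lambda^*\Lambda$, with $\Lambda$
holomorphic and invertible in the closed disc (matrix spectral factorization,
\cite{WM}). Changing the frame, we may therefore assume that
\[
   \alpha^*\alpha+\beta^*\beta=1\qquad(|w|=r).
\]
Write $\alpha=\sum\alpha_jw^j$ and $\beta=\sum\beta_jw^j$. Then $\beta_0=0$.
After multiplying by a constant unitary matrix we have $0<\alpha_0\leq1$.

Put $q:=d/\det\alpha$. The function $q\det(H\alpha+\beta)$ is holomorphic for
all $H$, and at each point some $H$ makes $H\alpha+\beta$ invertible. So $q$ is
holomorphic. The integrand in the definition of $T$ is $\log|q|$, and Jensen's
formula gives
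\[
   T=n_q-\log\det\alpha_0,\qquad n_q:=\sum_{q(w)=0}\log^+\frac r{|w|}.
\]
Thus $T\geq0$ and $\|\alpha_0^{-1}\|\leq\e^T$. By Parseval's identity,
\[
   \tr(1-\alpha_0^2)=\sum_{j\geq1}r^{2j}\left(\|\alpha_j\|_2^2+\|\beta_j\|_2^2\right).
\]
Since $-\log t^2\geq1-t^2+\frac12(1-t)^2$ for $0<t\leq1$, we obtain
\begin{equation}\label{defect}
   2T\geq2n_q+\tfrac12\|1-\alpha_0\|_2^2+
   \sum_{j\geq1}r^{2j}\left(\|\alpha_j\|_2^2+\|\beta_j\|_2^2\right).
\end{equation}
This gives the bound on $Z'(0)=\beta_1\alpha_0^{-1}$. It also shows that
$Z'(0)-\beta_1=\beta_1\alpha_0^{-1}(1-\alpha_0)$ is bounded in trace norm when
$T$ is bounded. As $\|\Theta\|\to0$, we may replace $Z'(0)$ by $\beta_1$ in
(\ref{theta}). Hence
\[
   \|\beta_1\|_2^2\geq\tau+\|\beta_1-\Theta\|_2^2-o(1).
\]
Together with (\ref{defect}) this gives $2T\geq\tau r^2-o(1)$.

If $2T\to\tau r^2$, then $\|\beta_1\|_2^2\to\tau$ and
$\|\beta_1-\Theta\|_2\to0$, and the sum of all the other terms in (\ref{defect})
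tends to zero. On a smaller disc, $q$ then has no zeros, and $\|\alpha-1\|_2$
and $\|\beta-w\Theta\|_2$ tend to zero uniformly. The remaining assertions
follow. \fin

In the next proof we use the orthogonality of principal minors, as is done in
\cite{BCG} for a different problem.

\begin{lemma}\label{gin}
Let $M\to\infty$. Let $Z$ be non-random holomorphic $M\times M$ matrices on a
fixed open disc centred at $0$, with $Z(0)=0$. Suppose that
\[
   \sup_w\|Z(w)-w\Theta\|_2\to0,\qquad\|\Theta\|\to0,\qquad\|\Theta\|_2^2\to\tau>0 .
\]
Then the zeros of $\det(G_0+M^{1/2}Z(w))$ converge in law to the restriction of
$\Gin(\tau/\pi)$ to the disc.
\end{lemma}

\Proof Write $G_0=V\,{\rm diag}(\sigma_i)\,U^*$, where
$\sigma_1\leq\sigma_2\leq\ldots$, and $U$,$V$ are Haar unitary matrices independent of each other and of the $\sigma_i$.
Put $y_i:=M^{-1/2}\sigma_i^{-1}$. Then
\[
   f(w):=\frac{\det(G_0+M^{1/2}Z(w))}{\det G_0}
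   =\sum_{I\subset\{1,\ldots,M\}}\Big(\prod_{i\in I}y_i\Big)\det(MV^*Z(w)U)_I ,
\]
where the index $I$ denotes a principal submatrix.

The variable $y_1^{-2}$ is exponential with mean one \cite{Ed}. If we delete
$j\geq1$ columns of $G_0$, the remaining matrix $G'$ satisfies
$\Ex\,\tr(G'^*G')^{-1}=(M-j)/j$. By interlacing, $\Ex\sum_{i>j}y_i^2\leq1/j$.
Hence $y_*:=\sum_ii^{1/2}y_i^2$ is bounded in probability.

Given the $y_i$, the terms of the sum are orthogonal, as one sees by multiplying
the columns of $U$ by independent phases. For $|I|=k$, the irreducibility of the
$k$-th exterior power gives
\[
   \Ex|\det(MV^*ZU)_I|^2=M^{2k}\binom Mk^{-2}\|\wedge^kZ\|_2^2
   \leq\frac{k^{2k}\|Z\|_2^{2k}}{k!}\leq C^kk!\,.
\]
If $I\not\subset\{1,\ldots,j\}$, then $\prod_{i\in I}i^{1/2}\geq(j\,k!)^{1/4}$.
The sum of all such terms therefore has conditional mean square at most
\[
   j^{-1/4}\sum_k(Cy_*)^k(k!)^{-1/4}.
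\]
So these terms are negligible in $\Lt$ of the disc as $j\to\infty$, uniformly in
$M$.

The other terms form a polynomial in $y_1,\ldots,y_j$ and in the $j\times j$
corner of $MV^*Z(w)U$. The corner of $MV^*(Z-w\Theta)U$ has mean square
$j^2\|Z-w\Theta\|_2^2\to0$. The Gram matrix of the first $j$ columns of
$M^{1/2}\Theta U$ tends to $\tau$ times the identity in probability, because the
variances of its entries are $O(\|\Theta\|^2\|\Theta\|_2^2)$. Conditioning on
$U$, we conclude that the corner of $MV^*\Theta U$ converges in law to
$\tau^{1/2}$ times a standard matrix.

Pass to a subsequence along which $(y_i)$ converges in law. Then $f$ converges
in law to a holomorphic function which equals $1$ at the origin, and whose law
does not depend on $Z$ or $\Theta$. By Hurwitz's theorem the zeros converge too.
To identify their limit take $Z(w)=(\tau/M)^{1/2}w$. The zeros are then the
eigenvalues of $-\tau^{-1/2}G_0$. \fin

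\section{Eigenvalues Inside the Pseudospectrum}

Our aim in this section is to apply these three lemmas to $P+\delta G$. We fix a
regular point $z$ and a radius $r$. Let $E$ and $R$ be given by proposition
\ref{quasi} with $k=k_0+5n$. Orthogonal complements are taken in $\HH$. The set
$\Xi_{h,z}$ is given near the origin by the zeros of $\det Y(w)$, where
\[
   Y(w):=\delta^{-1}A(z+sw)+G=\delta^{-1}\left(A(z+sw)-A(z)\Pi_E\right)+\tilde G
\]
and $\tilde G:=G+\delta^{-1}A(z)\Pi_E$.

We have $\|\tilde G-G\|_2\leq h^{4n}$. So the density of $\tilde G$ with respect
to the standard law is $1+o(1)$, uniformly on the set
$\|\tilde G\|_2\leq h^{-2n}$, which has probability $1-o(1)$. Moreover, shifting
one entry of a standard matrix by $t$ changes the mean of $\log|\det Y(w)|$ by
at most $\sqrt\pi|t|$. This is because the determinant is affine in that entry,
and $\Ex|\zeta+v|^{-1}\leq\sqrt\pi$ for a standard $\zeta$ and any $v\in\C$. We
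may therefore assume that $\tilde G$ is standard. This changes the law of
$\Xi_{h,z}$ by $o(1)$ in total variation, and $J_h(z,r)$ by $o(1)$.

Almost surely $Y(0)$ is injective on $E^\perp$. Then $F:=(Y(0)E^\perp)^\perp$ has
dimension $M$, and it depends only on $\tilde G|_{E^\perp}$. As a map from
$E\oplus E^\perp$ to $F\oplus F^\perp$,
\[
   Y(w)=\begin{pmatrix}G_0+Y_{11}(w)&Y_{12}(w)\\ G_1+Y_{21}(w)&K+Y_{22}(w)\end{pmatrix},
   \qquad Y_{ij}(0)=0 .
\]
Since $Y(0)|_E=\tilde G|_E$, the matrices $G_0$ and $G_1$ are standard and
independent, conditionally on $\tilde G|_{E^\perp}$. Put
\[
   d:=\det(K+Y_{22}),\qquad
   Z:=M^{-1/2}\left(Y_{11}-Y_{12}(K+Y_{22})^{-1}(G_1+Y_{21})\right).
\]
Up to a constant of modulus one, $\det Y=d\det(G_0+M^{1/2}Z)$, whatever the value
of $G_0$. So $(d,Z)$ is admissible, and it is independent of $G_0$. Averaging
first over $G_0$ in (\ref{J}) and using lemma \ref{ineq}, we see that its
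characteristic satisfies
\begin{equation}\label{budget}
   \Ex\,T\leq J_h(z,r)+o(1).
\end{equation}

\begin{lemma}\label{lower}
Let $h\to0$ along a sequence on which $J_h(z,r)$ is bounded. There are random
matrices $\Theta$, independent of $G_0$, for which (\ref{theta}) holds in
probability with $\tau=\pi\nu(z)$.
\end{lemma}

\Proof All estimates below hold in probability. From
$\Pi_FY(0)|_{E^\perp}=0$ we obtain
\[
   \|A^*\Pi_F\|\leq\delta\|\tilde G\Pi_{E^\perp}\|+h^k=o(\eta h^{1/2}),
\]
so (\ref{close}) and (\ref{comm}) apply. The same identity and proposition
\ref{quasi} give
\begin{equation}\label{first}
   \Pi_FA'|_E=-\Pi_FAR+O(h^k)=\delta\,\Pi_F\tilde GR+O(h^k).
\end{equation}
Define $B:=\delta^{-1}\Pi_FA'K^{-1}:F^\perp\to F$. Then, up to $o(1)$ in
Hilbert-Schmidt norm,
\begin{equation}\label{Zp}
   Z'(0)=sM^{-1/2}\left(\Pi_F\tilde GR-BG_1\right).
\end{equation}

We first bound $R$ and $B$ from below. Fix a real $a\in\Ic(\BB)$. For a unit
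vector $e\in E$ we have
$\langle Re,A^*\Pi a^\w e\rangle=\langle e,a^\w e\rangle+o(1)$. The inequality
$h\|x\|^2\geq2\,\Re\langle x,y\rangle-h^{-1}\|y\|^2$ and (\ref{comm}) give
\begin{equation}\label{lowR}
   h\|Re\|^2\geq\langle(2a-a^2b)^\w e,e\rangle-o(1).
\end{equation}
For a unit vector $f\in F$ put $v:=(1-\Pi_E)\Pi a^\w f$. By (\ref{first}) and the
bound on $\|R\|$ we have $\|\Pi_FA'\Pi_E\|=o(1)$. Hence
\[
   \langle\delta Kv,B^*f\rangle=\langle A'v,f\rangle=-\langle a^\w f,f\rangle+o(1).
\]
Also $\delta Kv=A\Pi a^\w f+o(h^{1/2})$. As before we obtain
\begin{equation}\label{lowB}
   h\|B^*f\|^2\geq\langle(2a+a^2b)^\w f,f\rangle-o(1).
\end{equation}
Choose $C_0$ such that $C_0^2$ exceeds the right hand sides of (\ref{lowR}) and
(\ref{lowB}). Let $R_0$ and $B_0$ be obtained from $R$ and $B$ by replacing each
singular value $\sigma$ by $\min(\sigma,C_0h^{-1/2})$. We sum (\ref{lowR}) and
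(\ref{lowB}) over bases of singular vectors, and use (\ref{close}) and
(\ref{trace}). The result is
\begin{equation}\label{mass}
   s^2\left(\|R_0\|_2^2+\|B_0\|_2^2\right)\geq
   \pi\nu(z)-\pi\int(1-a|b|)^2\,d\mu_z-o(1).
\end{equation}

Now put
\[
   \Theta:=sM^{-1/2}\left(\Pi_F\tilde GR_0-B_0G_1\right).
\]
The subspace $F$ is not independent of $\tilde GR_0$, so we argue as follows. Let
$E_1\subset E^\perp$ be the range of $R$, and let
\[
   {\cal W}:=\FF+\left(Y(0)(E+E_1)^\perp\right)^\perp .
\]
This space contains $F$ and $\FF$, it has dimension $O(M)$, and it is
independent of $\tilde G|_{E_1}$. Hence
$\|\Pi_{\cal W}\tilde GR_0\|\leq C(M/h)^{1/2}$. The same bound holds for
$B_0G_1$, since $B_0$ has rank at most $M$. Therefore
\[
   \|\Theta\|\leq Csh^{-1/2}=O(h^{(n-1)/2})\to0 .
\]
By (\ref{close}), replacing $\Pi_F$ by $\Pi_\FF$ changes
$\|\Pi_F\tilde GR_0\|_2^2$ by $o(M^2/h)$. The quantities
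$\|\Pi_\FF\tilde GR_0\|_2^2$ and $\|B_0G_1\|_2^2$ are Gaussian quadratic forms,
the second one conditionally on $B_0$, and their variances are $O(M^2/h^2)$.
Thus
\begin{equation}\label{lln}
   \|\Pi_F\tilde GR_0\|_2^2+\|B_0G_1\|_2^2
   =M\left(\|R_0\|_2^2+\|B_0\|_2^2\right)+o(M^2/h).
\end{equation}

It remains to control the mixed terms in $\langle Z'(0),\Theta\rangle$. By
(\ref{budget}) and lemma \ref{rigid}, $\|Z'(0)\|_2$ is bounded in probability. A
circular complex Gaussian vector $x$ with any mean satisfies
$\Ex\,\e^{-t\|x\|^2}\leq(1+t\,\Ex\|x\|^2)^{-1}$, as is seen by diagonalizing the
covariance. Applying this to (\ref{Zp}), conditionally on
$\tilde G|_{E^\perp}$, we find that
\[
   s^2M^{-1}\|\Pi_F\tilde GR\|_2^2+s^2\|B\|_2^2
\]
is bounded in probability. The mixed terms
\[
   s^2M^{-1}\langle\Pi_F\tilde GR,B_0G_1\rangle,\quad
   s^2M^{-1}\langle BG_1,\Pi_F\tilde GR_0\rangle,\quad
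   s^2M^{-1}\langle\Pi_F\tilde GR_0,B_0G_1\rangle
\]
are conditionally centred Gaussian variables. Their variances are therefore
$O(s^2/(Mh))$, and they tend to zero.

Finally $RR_0^*\geq R_0R_0^*$ and $B_0^*B\geq B_0^*B_0$. Since $s^2M/h$ is
bounded, (\ref{lln}) gives
\[
   2\,\Re\langle Z'(0),\Theta\rangle-\|\Theta\|_2^2\geq
   s^2\left(\|R_0\|_2^2+\|B_0\|_2^2\right)-o(1).
\]
As $z$ is regular, the choice of $a$ makes the integral in (\ref{mass})
arbitrarily small. A diagonal argument completes the proof. \fin

We can now show that the local statistics are determined by the mean density.

\begin{theorem}\label{crit}
For every regular $z$ and every $r>0$,
\[
   \liminf_{h\to0}J_h(z,r)\geq\frac{\pi r^2}2\,\nu(z).
\]
If $J_h(z,r)\to\pi r^2\nu(z)/2$ for $r=1,2,\ldots$ along a sequence $h\to0$, then
$\Xi_{h,z}$ converges in law to $\Gin(\nu(z))$ along this sequence.
\end{theorem}

\Proof We may assume that $J_h(z,r)$ is bounded. Then $T\geq0$ is bounded in
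probability. Lemmas \ref{rigid} and \ref{lower} give
$T\geq\pi r^2\nu(z)/2-o(1)$ in probability. With (\ref{budget}) this proves the
first assertion.

Under the second hypothesis, the same two inequalities force
$T\to\pi r^2\nu(z)/2$ in probability. By lemma \ref{rigid}, on the disc
$|w|\leq r/2$ the function $d$ has no zeros with probability tending to one, and
\begin{equation}\label{lin}
   \sup_w\|Z(w)-w\Theta\|_2\to0,\qquad\|\Theta\|_2^2\to\pi\nu(z)
\end{equation}
in probability. We condition on $(d,Z,\Theta)$ and apply lemma \ref{gin}. This
gives the convergence in $|w|<r/2$, and $r$ is arbitrary. \fin

\begin{theorem}[Ginibre law]\label{main}
Let $n\geq2$, and let $P$, $\Omega$ and $G$ be as in section 2. Assume
(\ref{bracket}) and (\ref{delta}). Then
\[
   \lim_{h\to0}\int_\Omega{\rm dist}\left(\Xi_{h,z},\,\Gin(\nu(z))\right)dz=0 .
\]
\end{theorem}

\Proof Let $\varphi\geq0$ be continuous with compact support in $\Omega$. By
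theorem \ref{crit} and dominated convergence, the negative part of
$\varphi\,(J_h(\cdot,r)-\pi r^2\nu/2)$ tends to zero in ${\rm L}^1$. The integral
of this function tends to zero by proposition \ref{weyl}. Hence
$J_h(\cdot,r)\to\pi r^2\nu/2$ in ${\rm L}^1_{\rm loc}(\Omega)$.

Every sequence $h\to0$ therefore has a subsequence along which the hypothesis of
theorem \ref{crit} holds for almost every $z$. Along this subsequence the
integral tends to zero by bounded convergence. \fin

No averaging over $G$ is needed in order to observe these statistics.

\begin{corollary}\label{single}
Let $\Phi$ be a bounded continuous function of point configurations, and let
$\varphi\in{\rm L}^1(\Omega)$. Then, in probability,
\[
   \int_\Omega\varphi(z)\,\Phi(\Xi_{h,z})\,dz\to
   \int_\Omega\varphi(z)\,\Ex\,\Phi(\Gin(\nu(z)))\,dz .
\]
\end{corollary}

\Proof Let $\Phi_r(\Xi)$ be the average of $\Phi(\Xi-w)$ over $|w|\leq r$. We
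have $\Xi_{h,z}-w=\Xi_{h,z+sw}$, and translations are continuous in
${\rm L}^1$. So replacing $\Phi$ by $\Phi_r$ changes the left hand side by
$o(1)$. By theorem \ref{main}, the mean absolute difference of the two sides has
upper limit at most
\[
   \int_\Omega|\varphi(z)|\;\Ex\left|\Phi_r(\Gin(\nu(z)))-\Ex\,\Phi(\Gin(\nu(z)))\right|dz .
\]
This tends to zero as $r\to\infty$, by the ergodic theorem. \fin

We turn to the stability of the new eigenvalues. Let $\kappa(\lambda)$ be the
index of instability of an eigenvalue $\lambda$ of $P+\delta G$, that is, the
norm of its spectral projection.

\begin{theorem}\label{index}
Assume the hypotheses of theorem \ref{main}. Let $\varphi$ be continuous with
compact support in $\Omega$, and let $\Phi$ be bounded and continuous on
$(0,\infty)$. Then
\[
   s^2\,\Ex\sum_\lambda\varphi(\lambda)\,
   \Phi\!\left(\frac h{\delta^2\kappa(\lambda)^2}\right)\to
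   \int_\Omega\varphi(z)\nu(z)\int_0^\infty
   \Phi\!\left(\frac{2t}{\hat b(z)}\right)t\e^{-t}\,dt\,dz .
\]
\end{theorem}

\Proof We may assume that $\varphi\geq0$ and $0\leq\Phi\leq1$. It is enough to
show that the lower limit of the left hand side is at least the right hand side.
Indeed, we can apply this also to $1-\Phi$ and use proposition \ref{weyl}. We
pass to a subsequence as in the proof of theorem \ref{main}, so that (\ref{lin})
holds for almost every $z$. Put
\[
   \varrho_h(z):=\liminf_{\varepsilon\to0}\frac1{\pi\varepsilon^2}\,
   \Ex\sum_{|\lambda-z|<s\varepsilon}\Phi\!\left(\frac h{\delta^2\kappa(\lambda)^2}\right).
\]
By Lebesgue's differentiation theorem the left hand side is at least
$\int\varphi\varrho_h\,dz$. By Fatou's lemma it suffices to bound
$\liminf\varrho_h(z)$ from below for almost every $z$.

We restrict to the event $\|\tilde G\|_2<h^{-2n}$. At the cost of a factor
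$1+o(1)$, we may then take $\tilde G$ to be standard. Fix all the variables
except $G_0$. Let $H$ be a matrix of corank one, and let $e\in E$ and $f\in F$ be
unit vectors with $He=0$ and $H^*f=0$. Put $\zeta:=M\langle Z'(0)e,f\rangle$. If
$\zeta\neq0$ and $G_0$ is near $H$, then $\det Y$ has a simple zero $w(G_0)$ near
$0$. It depends holomorphically on $G_0$, and its gradient at $H$ has length
$M^{1/2}/|\zeta|$. By the coarea formula, the density of such zeros at $w=0$ is
the integral of $|\zeta|^2/M$ over the hypersurface $\det H=0$, with respect to
the surface measure times the Gaussian density.

This measure is invariant under left and right unitary multiplication. So, after
normalization, it makes $e$ and $f$ independent and uniform. Its total mass is
$M/\pi$, as we see by applying the same formula to the eigenvalues of $G_0$.
Since the hypersurface is a cone, $\|H\|_2^2$ has a gamma distribution with mean
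$M^2-1$, and the restriction on $\|\tilde G\|_2$ has probability $1-o(1)$. By
Fatou's lemma in $\varepsilon$,
\begin{equation}\label{KR}
   \varrho_h(z)\geq\frac{1-o(1)}\pi\,\Ex\left[|\zeta|^2\,
   \Phi\!\left(\frac h{\delta^2\kappa^2}\right){\bf 1}_{\|\tilde G\|_2<h^{-2n}}\right],
\end{equation}
where now $G_0=H$, and $\kappa$ is the index of the eigenvalue $z$. By
(\ref{lin}) and the proof of lemma \ref{gin} with $j=1$, the variable
$|\zeta|^2$ converges in law to $\pi\nu(z)t$, where $t$ has density $\e^{-t}$.

Let us compute $\kappa$. The null vectors of $Y(0)$ and $Y(0)^*$ are $e-x$ and
$f$, where $x:=K^{-1}G_1e\in E^\perp$. The corresponding eigenvectors of
$P+\delta G$ and its adjoint are $I(e-x)$ and $I_*f$. Their inner product is
\[
   -\langle A'(e-x),f\rangle=-\delta s^{-1}M^{-1/2}\zeta .
\]
We claim that both eigenvectors have norm $1+o(1)$ in probability. For $I_*f$
this follows from proposition \ref{red}. From $Kx=G_1e$ we get
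$\|Ax\|=o(\eta h^{1/2})(1+\|x\|)$, so that $x$ lies within $o(1)(1+\|x\|)$ of
$\EE$. For a unit vector $y\in E^\perp$,
\[
   \Ex|\langle x,y\rangle|^2=\Ex\|(K^{-1})^*y\|^2\leq1/M .
\]
Indeed, $\|(K^{-1})^*y\|^{-1}$ is the distance from $Ky$ to
$K(E^\perp\ominus y)$, which is the length of a shifted standard vector in
$\C^{M+1}$. By (\ref{close}),
\[
   \Ex\|\Pi_\EE x\|^2\leq M^{-1}\|\Pi_\EE(1-\Pi_E)\|_2^2\to0 .
\]
Hence $x\to0$ in probability, and the claim follows from proposition \ref{red}.

Using (\ref{dim}) we conclude that
\[
   \frac h{\delta^2\kappa^2}=(1+o(1))\,\frac{h|\zeta|^2}{s^2M}
   =(1+o(1))\,\frac{2|\zeta|^2}{\pi\nu(z)\hat b(z)} .
\]
Together with (\ref{KR}) this gives
\[
   \liminf\varrho_h(z)\geq\nu(z)\int_0^\infty\Phi(2t/\hat b(z))\,t\e^{-t}\,dt,
\]
as required. \fin

The assumption $n\geq2$ is used to obtain $M\to\infty$ and $\|\Theta\|\to0$, and
by \cite{NV} theorem \ref{main} is false for $n=1$. Condition (\ref{bracket})
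cannot be dropped either, since the eigenvalues of a normal operator move by at
most $\delta\|G\|$.

Our proof leaves two questions open. It identifies the limit in measure with
respect to $z$, and not at each prescribed point. It also uses the Gaussian law
of $G$ in an essential way. We expect that neither restriction is needed for the
oscillator.

\begin{conjecture}
Let $P=-h^2\Delta+c|x|^2$ and $n\geq2$, and assume (\ref{delta}). Let the entries
of $G$ in the Hermite basis be independent copies of a bounded variable $\zeta$
with $\Ex\zeta=\Ex\zeta^2=0$ and $\Ex|\zeta|^2=1$. Then $\Xi_{h,z}$ converges in
law to $\Gin(\nu(z))$ for every $z\in\Omega$.
\end{conjecture}

For Gaussian entries, theorem \ref{crit} reduces the convergence at a prescribed
point to an upper bound for the mean density there.

\end{document}
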